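\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\UU}{\mathcal U}
\newcommand{\e}{\epsilon}

\begin{document}

\title[Affine Stein--Tomas theorem]{The affine Stein--Tomas theorem for hypersurfaces in $\R^n$, $n\le 9$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Stein--Tomas restriction theorem with affine surface measure for every compact smooth hypersurface in $\R^n$, $n\le9$. No convexity or finite type condition is imposed. At the endpoint the power of the curvature has to be raised by $\e$, and this is necessary. In every dimension, we deduce a damped version of Greenleaf's theorem for up to eight principal curvatures.
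\end{abstract}

\maketitle

\section{Introduction}

Let $\phi:\R^{n-1}\to\R$ be smooth. We study Fourier restriction to the hypersurface
\begin{equation}
\mathcal M_\phi:=\{(\xi,\phi(\xi)):\xi\in[0,1]^{n-1}\}.
\end{equation}
Put $H_\phi:=\det D^2\phi$ and $p_n:=\frac{2(n+1)}{n+3}$. If $H_\phi$ has no zeros, the Stein--Tomas theorem \cite{To,St} says that the Fourier transform maps $L^{p_n}(\R^n)$ into $L^2(\mathcal M_\phi)$. The affine restriction problem asks whether the following measure compensates for arbitrary vanishing of $H_\phi$.

\begin{definition}
The affine surface measure of a $C^2$ hypersurface $S\subset\R^n$ with Gaussian curvature $\kappa$ is $d\mu_S:=|\kappa|^{\frac1{n+1}}\,d\mathrm{Area}$. On the graph of $\phi$ it equals $|H_\phi(\xi)|^{\frac1{n+1}}d\xi$.
\end{definition}

\begin{theorem}\label{main}
Let $2\le n\le9$, and let $\phi:\R^{n-1}\to\R$ be any smooth function.
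\begin{enumerate}
\item For every $\e>0$,
\begin{equation}\label{main1}
\int_{[0,1]^{n-1}}|\hat f(\xi,\phi(\xi))|^2|H_\phi(\xi)|^{\frac1{n+1}+\e}\,d\xi\le C_{\phi,\e}\|f\|_{L^{p_n}(\R^n)}^2.
\end{equation}
\item For every $1\le p<p_n$,
\begin{equation}\label{main2}
\int_{[0,1]^{n-1}}|\hat f(\xi,\phi(\xi))|^2|H_\phi(\xi)|^{\frac1{n+1}}\,d\xi\le C_{\phi,p}\|f\|_{L^{p}(\R^n)}^2.
\end{equation}
\end{enumerate}
The constants depend on $\phi$ only through bounds for finitely many derivatives on $[-1,2]^{n-1}$.
\end{theorem}

By a partition of unity, the theorem applies to every compact smooth hypersurface. The exponent $p_n$ cannot be increased, and \eqref{main1} can fail with $\e=0$ (Appendix \ref{sharp}). We do not settle the problem for $n\ge10$. Appendix \ref{high} identifies the one step where the dimension matters.

The dual form of \eqref{main1} is a Strichartz estimate for an arbitrary dispersion relation.

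\begin{corollary}\label{strich}
Let $1\le d\le8$, let $\phi:\R^d\to\R$ be smooth, and let $\e>0$. If $\hat g$ is supported in $[0,1]^d$, then
\begin{equation}
\big\|e^{it\phi(D)}|H_\phi(D)|^{\frac1{2(d+2)}+\e}g\big\|_{L^{2(d+2)/d}(\R^{d+1})}\le C_{\phi,\e}\|g\|_{L^2(\R^d)}.
\end{equation}
\end{corollary}

The next application has no restriction on $n$. Greenleaf \cite{Gl} proved $L^{p_{k+1}}\to L^2$ restriction when $k$ principal curvatures stay away from zero. We can let them vanish.

\begin{corollary}\label{green}
Let $n\ge2$ and $1\le k\le\min(8,n-1)$. Let $\kappa_k(\xi)$ be the product of the $k$ largest absolute values of the principal curvatures of $\mathcal M_\phi$. For every $\e>0$,
\begin{equation}
\int_{[0,1]^{n-1}}|\hat f(\xi,\phi(\xi))|^2\kappa_k(\xi)^{\frac1{k+2}+\e}\,d\xi\le C_{\phi,\e}\|f\|_{L^{p_{k+1}}(\R^n)}^2.
\end{equation}
\end{corollary}

\subsection{Comparison to restriction estimates in the literature}

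The affine theory of plane curves goes back to Sj\"olin \cite{Sj}. In $\R^3$, Carbery, Kenig and Ziesler \cite{CKZ} treated graphs of homogeneous polynomials, and Li \cite{Li} obtained sharp $L^2$ estimates for all compact smooth surfaces. Li's theorem is the closest earlier result. In higher dimensions, Oberlin \cite{Ob} proved a uniform estimate in a part of the Stein--Tomas range, and Gressman \cite{Gr} studied the geometric condition on the measure that Knapp examples force. We know of no published version of Theorem \ref{main} with $n\ge4$.

The two standard methods run into counterexamples. Stein's interpolation argument would need the Fourier transform of $|\kappa|^{1/2}d\mathrm{Area}$ to decay at the rate $\frac{n-1}2$. This fails in high dimensions, even for convex analytic hypersurfaces \cite{CDMM}. Li's proof uses decoupling for surfaces, building on Li and Yang \cite{LY}. For non-convex surfaces in $\R^3$, Guth, Maldague and Oh \cite{GMO} showed that $\ell^2$ decoupling holds with a mildly overlapping family of flat boxes, although it fails with a partition. They also showed that logarithmic overlap no longer suffices in $\R^4$.

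Our proof uses no decoupling. We decompose the support of $f$ in physical space, where the pieces need not be convex. As in \cite{GMO}, one partition is not enough, and we use several overlapping ones.

\subsection{Example: a fourfold in $\R^8$}

Suppose that $f$ is concentrated near a variety $Z$ of dimension $m$. A polynomial partition of degree $D$ cuts $Z$ into about $D^m$ cells, and a wave packet meets about $D$ of them. Passing to the cells costs a factor $D^{1-2m/(n+1)}$, which is acceptable exactly when $2m\ge n+1$. For
\[
Z=\{(s,t,s\otimes t):s,t\in\R^2\}\subset\R^8
\]
the cost is $D^{1/9}$. However, either $s$ or $t$ is constant on each line in $Z$. For wave packets along lines of the first kind we can cut $Z$ according to $s$, and for the second kind according to $t$. Each packet then meets essentially one piece of its own partition. Lemma \ref{lines} supplies such decompositions for every variety of dimension $m\le\min(4,n/2)$.

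\subsection{Proof strategy/structure of the paper}

Section \ref{sec2} concerns an arbitrary operator each of whose values depends only on the input near one line. We show that it is small on $L^{p_n}$ if it gains a power on thin slabs. The proof combines the polynomial partitioning of Guth and Katz \cite{GK}, which Guth \cite{Gu} brought into restriction theory, with the geometry of varieties covered by lines.

Section \ref{sec3} treats semialgebraic hypersurfaces. We rescale a nearly extremal convex set to unit size, in the manner of a two-ends reduction. Section \ref{sec2} then handles the part of the hypersurface that is flat on large discs. The remainder lies in a few strips. There we bound the affine measure by those of hypersurfaces in $\R^{n-1}$ and use induction on $n$.

Section \ref{sec4} passes to smooth hypersurfaces, and Section \ref{sec5} proves the corollaries.

\subsection{Notations}

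We set $\hat f(\xi)=\int f(x)e^{-ix\cdot\xi}dx$ and $d=n-1$. Unless stated otherwise $p=p_n$, so that
\begin{equation}\label{exps}
\frac2p-1=\frac2{n+1},\qquad \frac2{p'}=\frac{n-1}{n+1}.
\end{equation}
The closed ball of radius $r$ about the origin is $B_r$. A slab of width $s$ is the closed region between two parallel hyperplanes at distance $s$. We write $A_1\lesssim A_2$ for $A_1\le CA_2$.

A semialgebraic set has complexity at most $E$ if it is a Boolean combination of at most $E$ polynomial inequalities of degree at most $E$. The complexity of a function is that of its graph. We use the following standard facts \cite{BCR,YC}, in which all bounds depend only on the complexity and the dimension.
\begin{itemize}
\item Projections, boundaries and derivatives have bounded complexity, and semialgebraic selections exist.
\item The boundary of a set in $\R^k$ has dimension less than $k$, and a function on $\R^k$ is $C^3$ off a set of dimension less than $k$.
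\item A set with finite fibers in a coordinate direction is a union of $O(1)$ graphs.
\item A function of one variable is monotone between $O(1)$ break points, which depend semialgebraically on parameters.
\item A $C^2$ hypersurface $S\subset B_R$ has area $O(R^{n-1})$, and $\int_S|\kappa|\,d\mathrm{Area}\lesssim1$.
\end{itemize}
The last fact and H\"older's inequality give, for measurable $S'\subset S$,
\begin{equation}\label{mass}
\mu_S(S')\lesssim\mathrm{Area}(S')^{\frac n{n+1}}.
\end{equation}

For $f$ supported in $B_1$, define
\[
\A f(\xi):=\int_{\R^n}|\hat f(\xi+\eta)|^2(1+|\eta|)^{-n-1}d\eta.
\]
Since $\hat f$ is reproduced by convolution with a Schwartz function,
\begin{equation}\label{locconst}
|\hat f(\xi+\zeta)|^2\lesssim\A f(\xi+\zeta)\lesssim(1+|\zeta|)^{n+1}\A f(\xi).
\end{equation}
Modulation changes neither the support nor the norm of $f$. So an estimate $\int|\hat f|^2d\mu\le C\|f\|_p^2$ for all $f$ supported in a given subset of $B_1$ implies the same estimate, up to a constant, with $\A f$ in place of $|\hat f|^2$.

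\section{Operators localized to lines}\label{sec2}

Let $\LL$ be the compact space of lines in $\R^n$ that meet $B_2$.

\begin{definition}
Let $\Omega$ be a measure space with a measurable map $\omega\mapsto\ell_\omega\in\LL$. A bounded linear operator $\T:L^p(B_1)\to L^2(\Omega)$ is $\delta$-local if, for each $f$, we have $\T f(\omega)=0$ for almost every $\omega$ with $\operatorname{dist}(\ell_\omega,\operatorname{supp}f)>\delta$.
\end{definition}

\begin{theorem}\label{local}
Let $2\le n\le9$ and $\e,\eta>0$. There is $\delta>0$ with the following property. Suppose that $\T$ is $\delta$-local and that, for every $s>0$,
\begin{equation}\label{slab}
\|\T f\|_2\le s^\e\|f\|_p\quad\text{whenever $f$ is supported in a slab of width $s$.}
\end{equation}
Then $\|\T f\|_2\le\eta\|f\|_p$ for all $f\in L^p(B_1)$.
\end{theorem}

\subsection{Passing to the limit}

Suppose the theorem is false. Then there are $\delta_k$-local operators $\T_k$ satisfying \eqref{slab}, with $\delta_k\to0$, and unit vectors $f_k\in L^p$, $g_k\in L^2$ with $|\int(\T_kf_k)g_k|\ge\eta$. Let $\nu_k=|f_k|^pdx$, and let $\lambda_k$ be the pushforward of $|g_k|^2d\omega$ to $\LL$. For $a\in C(B_1)$ and $b\in C(\LL)$ put
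\[
I_k(a,b)=\int\T_k(af_k)(\omega)\,b(\ell_\omega)g_k(\omega)\,d\omega.
\]
By \eqref{slab} with $s=2$, we have $|I_k(a,b)|\le2^\e\|a\|_{L^p(\nu_k)}\|b\|_{L^2(\lambda_k)}$.

Along a subsequence, $\nu_k\to\nu$ and $\lambda_k\to\lambda$ weakly. By separability we may also assume that $I_k(a,b)$ converges for all $a,b$. The limit has the form $\int(\T a)b\,d\lambda$ for a bounded operator
\[
\T:L^p(\nu)\to L^2(\lambda),\qquad\T1\ne0.
\]
This operator satisfies \eqref{slab}, as one sees by approximating with continuous functions supported in slightly wider slabs. Moreover, for Borel sets $X\subset B_1$ and $\UU\subset\LL$,
\begin{equation}\label{exact}
\T(1_Xa)=0\ \text{ $\lambda$-a.e. on $\UU$, if no line of $\UU$ meets $X$.}
\end{equation}
Indeed, by inner regularity we may take $X$ and $\UU$ compact. The lines of $\UU$ are then at positive distance from $X$. Hence $I_k(a,b)=0$ for large $k$ and all continuous $a,b$ supported near $X$ and $\UU$, and \eqref{exact} follows by approximation.

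Let $X_i$ be finitely many disjoint semialgebraic sets, and suppose that $a$ vanishes outside their union. If each line of $\UU$ meets at most $M$ of them, then \eqref{exact} and Cauchy--Schwarz give
\begin{equation}\label{CS}
\|\T a\|_{L^2(\UU)}^2\le M\sum_i\|\T(1_{X_i}a)\|_2^2.
\end{equation}
We will reach a contradiction by proving that $\T=0$.

\subsection{Induction on the dimension of the support}

We use polynomial partitioning in the following form \cite{GK,Gu}. Given a finite Borel measure on $\R^m$ and $D\ge1$, there is a nonzero polynomial $P$ of degree at most $D$ such that each component of $\{P\ne0\}$ carries at most a fraction $C_mD^{-m}$ of the mass. The usual proof applies to singular measures too, because the ham sandwich theorem still gives each open side at most half of the mass.

We also need a geometric lemma, proved in Subsection \ref{geom}.

\begin{lemma}\label{lines}
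Let $Z\subset\PP^n(\C)$ be an irreducible variety of dimension $1\le m\le4$. There are a proper algebraic subset $Z_0\subset Z$, an integer $N$, and a semialgebraic map $\ell\mapsto\Pi(\ell)$ on the set of lines contained in $Z$, such that
\begin{enumerate}
\item $\Pi(\ell)$ is a linear subspace of dimension at most $2m-1$ containing $\ell$,
\item for each $x\in Z\setminus Z_0$, the map $\Pi$ takes at most $N$ values on the lines through $x$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{local}]
We show by induction on $m$ that $\T a=0$ whenever $a$ vanishes outside an algebraic set $Z\subset\C^n$ of dimension at most $m$. The empty set starts the induction, and $m=n$ gives $\T=0$. By linearity we may assume that $Z$ is irreducible of dimension $m$. By the induction hypothesis, we may set $a$ equal to zero on any proper algebraic subset of $Z$.

\emph{Case 1: $2m\ge n+1$.} Choose a real linear map $\pi$ to $\R^m$ whose complexification maps $Z$ onto a Zariski dense subset of $\C^m$. Apply polynomial partitioning to $\pi_*(|a|^p\nu)$. Since $P\circ\pi$ does not vanish identically on $Z$, we may assume that $a=0$ on its zero set.

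Divide $B_1$ into parallel half-open slabs of width $1/D$. Let $X_i$ be their intersections with the preimages of the components of $\{P\ne0\}$. Every line meets $O(D)$ of the $X_i$, and $\|1_{X_i}a\|_p^p\lesssim D^{-m}\|a\|_p^p$. By \eqref{CS}, \eqref{slab} and \eqref{exps},
\[
\|\T a\|_2^2\lesssim D^{1-2\e}\sum_i\|1_{X_i}a\|_p^2\lesssim D^{1-2\e-\frac{2m}{n+1}}\|a\|_p^2\le D^{-2\e}\|a\|_p^2.
\]
Letting $D\to\infty$ gives $\T a=0$.

\emph{Case 2: $2m\le n$.} Since $n\le9$, we have $m\le4$. Let $\UU$ be the set of lines not contained in $Z$. Each meets $Z$ in at most $\deg Z$ points. Cut $Z\cap B_1$ by parallel slabs of width $s$. As $p\le2$, \eqref{CS} and \eqref{slab} give
\[
\|\T a\|^2_{L^2(\UU)}\le(\deg Z)s^{2\e}\|a\|_p^2.
\]
Thus $\T a=0$ on $\UU$. If $m=0$ there are no other lines.

For $m\ge1$, apply Lemma \ref{lines} to the projective closure of $Z$, and assume that $a=0$ on $Z_0$. Since $2m-1<n$, the real affine points of $\Pi(\ell)$ lie in a real hyperplane $h(\ell)$, which we choose as a semialgebraic function of $\Pi(\ell)$.

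Divide the hyperplanes meeting $B_2$ into finitely many semialgebraic classes $c$, so that within $B_1$ the hyperplanes of each class lie in one slab of width $s$. Let $\UU_c$ be the set of lines $\ell\in\LL$ contained in $Z$ with $h(\ell)\in c$. Let $X_c$ be the set of points of $B_1\setminus Z_0$ on these lines. By \eqref{exact}, $\T a=\T(1_{X_c}a)$ on $\UU_c$. The sets $X_c$ overlap at most $N$ times, so
\[
\sum_c\|\T a\|_{L^2(\UU_c)}^2\le s^{2\e}\sum_c\|1_{X_c}a\|_p^2\le s^{2\e}N^{2/p}\|a\|_p^2.
\]
Letting $s\to0$ closes the induction.
\end{proof}

\subsection{Varieties covered by lines}\label{geom}

Lemma \ref{lines} is close to the classification of varieties with many lines by Segre and Rogora \cite{Ro}. We give a direct proof. Step 1 is the integrability argument of Hwang and Mok (see \cite{Hw}), and Step 2 is Cartan's prolongation argument (see \cite{GH}).

\begin{proof}[Proof of Lemma \ref{lines}]
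The variety of lines in $Z$ has finitely many irreducible components, and it suffices to treat one of them, $F$. If its lines do not cover $Z$, put their union into $Z_0$ and set $\Pi(\ell)=\ell$. Otherwise the irreducible variety
\[
I=\{(x,\ell):x\in\ell\in F\}
\]
maps onto $Z$. Work in a small analytic neighborhood of a general point of $I$, on which $I\to Z$ is a submersion of complex manifolds with connected fibers. The directions of the lines in the fiber over $x$ form a connected complex submanifold $C_x\subset\PP(T_xZ)$. Let $j=\dim C_x$, and let $R_x\subset T_xZ$ be the vector space spanned by these directions. Then $R$ is a holomorphic distribution of some rank $r\le m$.

\emph{Step 1: $R$ is integrable.} Let $W(x,\ell)\subset R_x$ be the tangent space along $\ell$ to the cone over $C_x$. It has dimension $j+1$. We claim that the linear subspace of $\PP^n$ through $x$ with tangent space $W(x,\ell)$ does not depend on $x\in\ell$.

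Take a resolution $\tilde Z\to Z$. The strict transform of $\ell$ is a general member of a covering family of rational curves, hence is free \cite[II.3]{Ko}. That is, its normal bundle is $\mathcal N=\bigoplus\mathcal O(a_i)$ with $a_i\ge0$, and its deformations are unobstructed. They map to lines in $Z$, and these belong to $F$ because $\ell$ lies on no other component. Thus $T_\ell F=H^0(\mathcal N)$.

The map from $\mathcal N$ to the normal bundle $\mathcal O(1)^{n-1}$ of $\ell$ in $\PP^n$ is generically injective. Hence $a_i\le1$, and the summands $\mathcal O(1)$ map onto $\mathcal O(1)\otimes V$ for a fixed subspace $V\subset\C^{n-1}$. The deformations fixing $x$ are the sections of these summands that vanish at $x$. So the subspace in question is determined by $\ell$ and $V$, which proves the claim.

Now fix $y\in\ell$ close to $x$ and different from it. By the claim, the cone swept out by the nearby lines through $y$ has tangent space $W(x',\ell')$ at each point $x'\in\ell'$ near $x$. It is therefore an integral manifold of $R$. Consequently the Frobenius tensor
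\[
\Lambda^2R_x\to T_xZ/R_x
\]
vanishes on $\Lambda^2W(x,\ell)$ for every $\ell$ in the fiber over $x$.

If $r=m$ or $r=j+1$, the tensor is zero. If $j=0$, then $r=1=j+1$. Since $m\le4$, the only case left is $j=1$, $r=3$. Then $C_x$ is a plane curve that does not lie in a line. Its tangent lines are not concurrent, so the spaces $\Lambda^2W(x,\ell)$ span $\Lambda^2R_x$. The tensor is again zero.

\emph{Step 2: a leaf spans a space of dimension at most $2r-1$.} The nearby lines are tangent to $R$, so locally they lie in leaves. Write a leaf in affine coordinates as the graph of a vector valued function $g(t)$, $t\in\C^r$, and regard $C_t$ as a subset of $\PP^{r-1}$. For every linear functional $\alpha$, the quadratic form $\alpha\cdot D^2g(t)$ vanishes on $C_t$.

The Zariski closure of $C_t$ is irreducible and spans $\PP^{r-1}$. For $r=1,2,3,4$, such a variety lies on at most $0,0,1,3$ independent quadrics, respectively. Its secant variety is all of $\PP^{r-1}$. In particular
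\[
K_t=\{\alpha:\alpha\cdot D^2g(t)=0\}
\]
has codimension at most $r-1$.

On an open set where $\dim K_t$ is constant, take a holomorphic section $\alpha(t)\in K_t$. Differentiating in a direction $w$ gives
\begin{equation}\label{prolong}
\alpha\cdot D^3g(w,\cdot,\cdot)=-(\partial_w\alpha)\cdot D^2g.
\end{equation}
The symmetric trilinear form $c=\alpha\cdot D^3g$ therefore satisfies $c(w,v,v)=0$ for all $w$ and all $v\in C_t$. Its cubic form vanishes on the secant lines of $C_t$, so $c=0$. By \eqref{prolong}, $\partial_w\alpha\in K_t$. Hence $K_t$ is a constant space $K$, and $\alpha\cdot g$ is affine for $\alpha\in K$. The span of the leaf has dimension at most $r+\operatorname{codim}K\le2r-1$.

\emph{Step 3: definition of $\Pi$.} Let $\Pi(x,\ell)$ be the span of the leaf through $x$. The space $R_x$ is spanned by the direction of $\ell$ and finitely many of its derivatives along the fiber of $I\to Z$. So its preimage in the tangent bundle of $I$ is an algebraic distribution on a Zariski open set. In turn, $\Pi(x,\ell)$ is spanned by $x$ and finitely many of its derivatives along this distribution. Thus $\Pi$ is a rational map from $I$ to a Grassmannian $\mathbb G$.

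This map is locally constant on the fibers of both $I\to F$ and $I\to Z$. By the first property it descends to a rational map on $F$, with $\ell\subset\Pi(\ell)$. By the second, the closure $\Gamma\subset Z\times\mathbb G$ of the set of pairs $(x,\Pi(x,\ell))$ has dimension $m$. So the fibers of $\Gamma\to Z$ have bounded cardinality outside a proper algebraic subset, which we put into $Z_0$.

For an arbitrary $\ell\in F$, select $\Pi(\ell)$ semialgebraically from the closure of the graph of the rational map. By taking limits, $\ell\subset\Pi(\ell)$ and $(x,\Pi(\ell))\in\Gamma$ for all $x\in\ell$. Both assertions follow.
\end{proof}

\section{Semialgebraic hypersurfaces}\label{sec3}

\begin{theorem}[Uniform local estimate]\label{semi}
Let $2\le n\le9$, $\e>0$ and $R\ge1$. Let $S\subset B_R$ be a semialgebraic $C^2$ hypersurface of complexity at most $E$. For all $f$ supported in $B_1$,
\begin{equation}
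\int|\hat f|^2d\mu_S\le C_{E,\e}R^\e\|f\|_{p_n}^2.
\end{equation}
\end{theorem}

We argue by induction on $n$. Throughout this section we assume the theorem in dimension $n-1$ if $n\ge3$. Implicit constants may depend on $\e$ and on the complexity, while constants $C$ in exponents depend only on $n$. When $n=2$, the variable $u\in\R^{n-2}$ below is absent and empty determinants equal $1$.

\subsection{Estimates on strips}

\begin{lemma}\label{slice}
Let $\Phi$ be a semialgebraic $C^2$ function of bounded complexity on an open set $V\subset\R^{n-2}$, with graph in $B_{O(R)}$. Let $Y:V\to\R$ be measurable. For $f$ supported in $B_1$,
\begin{equation}
\int_V|\hat f(u,\Phi(u),Y(u))|^2|H_\Phi(u)|^{\frac1{n+1}}du\lesssim R^\e\|f\|_{p_n}^2.
\end{equation}
\end{lemma}

\begin{proof}
For $n=2$ this follows from $|\hat f|\lesssim\|f\|_{p_n}$. Let $n\ge3$, and let $g$ be supported in the unit ball of $\R^{n-1}$. The induction hypothesis gives
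\[
\int_V|\hat g(u,\Phi(u))|^2|H_\Phi|^{\frac1n}du\lesssim R^\e\|g\|_{p_{n-1}}^2.
\]
Minkowski's inequality in the last variable and Plancherel's theorem in the others give
\[
\int_V|\hat g(u,\Phi(u))|^2du\lesssim\|g\|_2^2.
\]
Interpolate with change of measure, giving the first estimate the weight $\frac n{n+1}$. The resulting density is $|H_\Phi|^{1/(n+1)}$, and by \eqref{exps} the resulting exponent is $p_n$. Apply this to $g=f(\cdot,x_n)$, and integrate over $|x_n|\le1$ by Minkowski's and H\"older's inequalities.
\end{proof}

A \emph{strip of width $\sigma$} is a subset of $\R^d$ which, after a permutation of the coordinates, has the form
\[
\{(\gamma(u)+z,u):u\in V,\ 0\le z\le\sigma\},
\]
where $\gamma$ is a semialgebraic function on $V\subset\R^{d-1}$.

\begin{proposition}\label{strip}
Let $\phi$ be a semialgebraic $C^3$ function on an open set $U\subset\R^d$, with $|\nabla\phi|\lesssim1$ and graph in $B_{O(R)}$. Let $\Sigma$ be a strip of width $\sigma\le\sigma_0$. Assume that $\phi$ and $\Sigma$ have bounded complexity. For $f$ supported in $B_1$,
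\begin{equation}\label{stripest}
\int_{\Sigma\cap U}|\hat f(\xi,\phi(\xi))|^2|H_\phi|^{\frac1{n+1}}d\xi\lesssim_{\sigma_0}R^{2\e}\|f\|_p^2.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{mass} we may assume that $R$ is large. After removing a null set, $V$ is open and $\gamma$ is $C^2$. Put
\[
\psi(z,u)=\phi(\gamma(u)+z,u),\qquad a=\partial_z\psi.
\]
Then $|a|\lesssim1$. The change of variables $(z,u)\mapsto\xi$ has Jacobian one, and the chain rule gives
\[
H_\phi=\det\begin{pmatrix}\partial_za&(\nabla_ua)^T\\ \nabla_ua&M\end{pmatrix},\qquad M=D_u^2\psi-aD_u^2\gamma.
\]
Expanding the determinant,
\begin{equation}\label{det}
H_\phi=(\partial_za+1)\det M-\det\big(M+\nabla_ua(\nabla_ua)^T\big).
\end{equation}
We also have
\[
\nabla_ua(\nabla_ua)^T=\tfrac12D_u^2(a^2)-aD_u^2a.
\]
So both matrices on the right of \eqref{det} are linear combinations, with bounded coefficients, of the $u$-Hessians of $\psi,\gamma,a,a^2$. Define
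\[
J(z,u)=\max_{\theta\in\{1,\dots,n\}^4}\big|\det D_u^2(\theta_1\psi+\theta_2\gamma+\theta_3a+\theta_4a^2)\big|.
\]
The determinant is a polynomial of degree at most $n-2$ in $\theta$, so $J$ controls it on bounded sets of $\theta$. Therefore
\begin{equation}\label{HJ}
|H_\phi|\lesssim(1+|\partial_za|)J.
\end{equation}

For fixed $u$, choose $O(1)$ break points in $[0,\sigma]$, including the endpoints, such that between consecutive ones $J(\cdot,u)$ is either nowhere defined, or defined and monotone. Let $K=\lceil R^\e\rceil$ and $z_i=i\sigma/K$ for $0\le i\le K$. Call $(z,u)$ good if $z$ is more than $\sigma/K$ away from every break point.

At a good point, both neighboring $z_i$ lie in the same interval of monotonicity as $z$. For one of them, $J(z,u)\le J(z_i,u)$. The corresponding point of the graph,
\[
X_i(u)=(\gamma(u)+z_i,u,\psi(z_i,u)),
\]
is within $O(\sigma_0)$ of $(\xi,\phi(\xi))$. Since $a$ is bounded and piecewise monotone in $z$, we have $\int(1+|\partial_za|)dz\lesssim_{\sigma_0}1$. By \eqref{HJ} and \eqref{locconst}, the contribution of the good points to \eqref{stripest} is at most a constant times
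\begin{equation}\label{goodsum}
\sum_{i=0}^K\int\A f(X_i(u))J(z_i,u)^{\frac1{n+1}}du.
\end{equation}
Each integral is over the domain of $X_i$.

Fix $i$ and one of the finitely many $\theta$, and set
\[
\Phi(u)=\frac{\theta_1\psi+\theta_2(\gamma+z_i)+\theta_3a+\theta_4a^2}{\sqrt{\theta_1^2+\theta_2^2}}\bigg|_{z=z_i}.
\]
The terms involving $a$ are bounded. After a rotation in the plane of the first and last coordinates, and a permutation, we have
\[
X_i(u)=(u,\Phi(u)+O(1),Y(u))
\]
for some function $Y$. Lemma \ref{slice} and \eqref{locconst} bound each integral in \eqref{goodsum} by $O(R^\e\|f\|_p^2)$. So the good points contribute $O(R^{2\e}\|f\|_p^2)$.

The other points lie in $O(1)$ strips of width $2\sigma/K$ and bounded complexity. Repeat the argument on these strips. After $O_{\sigma_0}(1/\e)$ rounds, we are left with boundedly many strips of width at most $R^{-n}$. The part of the graph above them has affine measure $O(1)$ by \eqref{mass}, and there we use $|\hat f|\lesssim\|f\|_p$. The number of rounds is bounded independently of $R$, so the same is true of all the complexities and constants.
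\end{proof}

\subsection{Proof of Theorem \ref{semi}}

We may assume that $\e\le\frac1{2p'}$. For a bounded measurable set $X$, let $\Lambda(X)$ be the norm of $f\mapsto\hat f$ from $L^p(X)$ to $L^2(\mu_S)$. It suffices to show $\Lambda(B_1)\lesssim R^{C\e}$.

\subsection*{Step 1. Affine normalization}

By \eqref{mass}, $\Lambda(X)\lesssim R^C|X|^{1/p'}$. Hence
\[
A:=\sup\{\Lambda(T)|T|^{-\e}:T\subset B_1\text{ a convex body}\}
\]
is finite, and we may assume $A\ge1$. Choose $T$ attaining at least half of the supremum. The same crude bound gives $|T|\gtrsim R^{-C}$, so
\begin{equation}\label{reduce}
\Lambda(B_1)\lesssim A\lesssim R^{C\e}\Lambda(T).
\end{equation}

An invertible linear map $L$ of frequency space multiplies affine surface measure by $|\det L|^{\frac{n-1}{n+1}}$. By \eqref{exps}, $\Lambda$ is unchanged when we apply $L$ to $S$ and $(L^T)^{-1}$ to $X$. It is also unchanged by translating $X$. By John's theorem we may therefore arrange that $B_{1/n}\subset T\subset B_1$. The new hypersurface, still called $S$, has complexity at most $E$. It lies in $B_{nR}$, because the original $T$ was contained in $B_1$.

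The choice of $T$ gives
\begin{equation}\label{twoends}
\Lambda(T\cap W)\lesssim s^\e\Lambda(T)\quad\text{for every slab $W$ of width $s$.}
\end{equation}
By \eqref{reduce}, it remains to prove $\Lambda(T)\lesssim R^\e$.

\subsection*{Step 2. Dichotomy: large flat discs and strips}

Up to a $\mu_S$-null set, $S$ is a union of $O(1)$ graphs over coordinate hyperplanes. Each is the graph of a $C^3$ semialgebraic function $\phi$ on an open set $U$, with $|\nabla\phi|\le\sqrt n$ and $H:=H_\phi\ne0$. Fix one of them, and write $w=|H|^{1/(n+1)}$. For a large constant $\rho$, to be chosen in Step 3, define
\begin{align*}
G&=\{\xi\in U:\|D^2\phi(\xi)\|\le\rho^{-4},\ |\nabla H(\xi)|\le\rho^{-4}|H(\xi)|\},\\
U_j&=\{\xi:\xi+B_{j\rho^2}\subset G\},\qquad j=1,2.
\end{align*}
We claim that $U\setminus U_2$ is covered, up to a null set, by $O(1)$ strips of width $O(\rho^4)$ and bounded complexity.

The set $U\setminus G$ is covered by $O(1)$ open sets of the forms
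\begin{equation}\label{bad}
\{|\partial_e^2\phi|>c\rho^{-4}\},\qquad\{|\partial_eH|>c\rho^{-4}|H|\},
\end{equation}
where $e$ runs through a fixed finite set of directions. A segment in direction $e$ contained in one of these sets has length $O(\rho^4)$. For the first set, this holds because $\partial_e\phi$ is bounded.

For the second set, note that along the segment $H$ satisfies a nontrivial polynomial equation $\sum_jb_j(t)H^j=0$ of bounded degree. On a subsegment of proportional length, each nonzero $|b_j|$ is comparable to a constant. At each point the two largest terms of the equation have comparable size. So on this subsegment, $\log|H|$ stays within $O(1)$ of a set of $O(1)$ numbers. By continuity its oscillation is $O(1)$, which gives the bound on the length.

It follows that $U\setminus U_2$ lies within distance $r=O(\rho^4)$ of the union $Y_0$ of the boundaries of $U$ and of the sets \eqref{bad}. Put $Y_i=Y_{i-1}+[-r,r]e_i$ for $1\le i\le d$. Then $U\setminus U_2\subset Y_d$, the set $Y_0$ is null, and
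\[
Y_i\setminus Y_{i-1}\subset\partial Y_{i-1}+[-r,r]e_i.
\]
Since $\dim\partial Y_{i-1}<d$, almost every line in direction $e_i$ meets it in a finite set. The right side is therefore a union of $O(1)$ strips, up to a null set. This proves the claim.

Proposition \ref{strip} now gives
\begin{equation}\label{sing}
\int_{U\setminus U_2}|\hat f(\xi,\phi(\xi))|^2w(\xi)\,d\xi\le C_\rho R^{2\e}\|f\|_p^2.
\end{equation}

\subsection*{Step 3. Wave packets on the flat part}

Implicit constants in this step do not depend on $\rho$. Fix a smooth $\chi\ge0$ supported in $B_{1/2}\subset\R^d$, with integral one. Then $|\hat\chi|\gtrsim1$ on $B_1$. For $a\in U_1$ and $y\in\R^d$ define
\[
\mathcal Wf(a,y)=\rho^{d/2}\int f(x,t)e^{-i(x\cdot a+t\phi(a))}\chi\big(\rho(y-x-t\nabla\phi(a))\big)\,dx\,dt.
\]
Give $U_1\times\R^d$ the measure $w(a)\,da\,dy$, and attach to $(a,y)$ the line $\{x+t\nabla\phi(a)=y\}$. We discard the pairs whose lines miss $B_2$, since $\mathcal Wf$ vanishes there. The operator $\mathcal W$ is $\rho^{-1}$-local. With $\phi_a(b)=\phi(a)+\nabla\phi(a)\cdot(b-a)$, Plancherel's theorem in $y$ gives
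\begin{equation}\label{planch}
\|\mathcal Wf\|_2^2=c\int_{U_1}\int_{\R^d}|\hat f(b,\phi_a(b))|^2\rho^{-d}\Big|\hat\chi\Big(\frac{b-a}\rho\Big)\Big|^2db\,w(a)\,da.
\end{equation}
If $a\in U_1$ and $|b-a|\le\rho^2$, then
\begin{equation}\label{flat}
b\in U,\qquad|\phi_a(b)-\phi(b)|\le1,\qquad w(a)\lesssim w(b)\lesssim w(a).
\end{equation}

By \eqref{locconst}, these pairs contribute $O(\int\A f\,d\mu_S)$ to \eqref{planch}. For $|b-a|>\rho^2$ we use
\[
|\hat f(b,\phi_a(b))|^2\lesssim|b-a|^{n+1}\A f(a,\phi(a)).
\]
The rapid decay of $\hat\chi$ then gives the same bound for the remaining pairs. Thus
\begin{equation}\label{upper}
\|\mathcal Wf\|_2\lesssim\Lambda(X)\|f\|_p\quad\text{for $f$ supported in $X\subset B_1$.}
\end{equation}

Conversely, let $b\in U_2$. Every $a$ with $|a-b|\le\rho$ belongs to $U_1$, and $|\hat f(b,\phi(b))|^2\lesssim\A f(b,\phi_a(b))$ by \eqref{flat}. Averaging over these $a$ and using \eqref{planch}, we obtain
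\begin{equation}\label{lower}
\int_{U_2}|\hat f(b,\phi(b))|^2w(b)\,db\lesssim\|\mathcal W\|_{L^p(T)\to L^2}^2\|f\|_p^2
\end{equation}
for $f$ supported in $T$.

By \eqref{twoends} and \eqref{upper}, the operator $\T f=c\Lambda(T)^{-1}\mathcal W(1_Tf)$ satisfies \eqref{slab}, with $c>0$ independent of $\rho$. Given $\eta>0$, Theorem \ref{local} provides $\rho=\rho(\e,\eta)$ such that
\[
\|\mathcal W\|_{L^p(T)\to L^2}\lesssim\eta\Lambda(T).
\]
Add \eqref{sing} and \eqref{lower}, and sum over the $O(1)$ graphs. The result is
\[
\Lambda(T)^2\le C_{E,\e}\,\eta^2\Lambda(T)^2+C_{E,\e,\rho}R^{2\e}.
\]
For small $\eta$ the first term can be absorbed. This proves $\Lambda(T)\lesssim R^\e$, and with it Theorem \ref{semi}. \qed

\section{General hypersurfaces}\label{sec4}

We now prove Theorem \ref{main}. It is enough to show that, for dyadic $\tau\lesssim1$ and every $0<\e<1/2$,
\begin{equation}\label{dyadic}
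\tau^{\frac1{n+1}}\int_{[0,1]^d\cap\{\tau\le|H_\phi|\le2\tau\}}|\hat f(\xi,\phi(\xi))|^2d\xi\lesssim\tau^{-C\e}\|f\|_{p_n}^2,
\end{equation}
with $C=C(n)$. Indeed, \eqref{main1} follows by summing in $\tau$. The left side of \eqref{dyadic} is also at most $\tau^{1/(n+1)}\|f\|_1^2$. For $p<p_n$ and small $\e$, interpolation gives a positive power of $\tau$, and \eqref{main2} follows.

By the classical Stein--Tomas theorem, we may assume that $\tau$ is small. At the cost of a factor $\tau^{-d\e}$, we may restrict $\xi$ to a cube $Q$ of side $\tau^\e$. Choose a smooth function $0\le\beta\le1$ which equals one on $Q\cap\{\tau\le|H_\phi|\le2\tau\}$, is supported in $2Q\cap\{\tau/2\le|H_\phi|\le4\tau\}$, and satisfies $|\partial^\alpha\beta|\lesssim_\alpha\tau^{-|\alpha|}$. Let $\mu$ be the measure $\tau^{1/(n+1)}\beta\,d\xi$ on the graph, and put
\[
K(x,t)=\tau^{\frac1{n+1}}\int e^{i(x\cdot\xi+t\phi(\xi))}\beta(\xi)\,d\xi.
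\]
Then $\int|\hat f|^2d\mu=\langle K*f,f\rangle$.

Let $R=\tau^{-A}$, where $A=A(n)$ is large. A Taylor polynomial $P$ of degree $O(A/\e)$ satisfies
\begin{equation}\label{taylor}
\|\phi-P\|_{C^2(4Q)}\lesssim R^{-1}.
\end{equation}
Write $K=K_0+K_\infty$ with $K_0=\Psi(\cdot/R)K$, where $\Psi\in C_c^\infty(B_2)$ equals one on $B_1$.

\subsection*{Step 1. Short distances}

By \eqref{taylor}, $|H_P|\gtrsim\tau$ on the support of $\beta$, and the graphs of $\phi$ and $P$ are $O(R^{-1})$ apart. Rescale and apply Theorem \ref{semi} and \eqref{locconst}. For $g$ supported in any cube of side $R$, we get
\[
\int|\hat g|^2d\mu\lesssim R^\e\|g\|_p^2.
\]
Split $f=\sum f_i$ along a grid of such cubes. The quantity $\langle K_0*f_i,f_j\rangle$ vanishes unless the two cubes are within distance $2R$. By Fourier inversion of $\Psi$, it is an integrable superposition of expressions $\int\hat g_i\overline{\hat g_j}\,d\mu$, where $g_i,g_j$ are modulations of $f_i,f_j$. Hence
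\[
|\langle K_0*f,f\rangle|\lesssim R^\e\sum_i\|f_i\|_p^2\le\tau^{-A\e}\|f\|_p^2.
\]

\subsection*{Step 2. Long distances}

We claim that
\begin{equation}\label{decay}
|K_\infty(x,t)|\lesssim\tau^{\frac1{n+1}-\frac12}|t|^{-d/2}.
\end{equation}
If $|x|$ is much larger than $|t|$, this follows from integration by parts. Otherwise $|t|\gtrsim R$, and we consider the critical points, where $\nabla\phi=-x/t$.

Where $|H_\phi|\gtrsim\tau$, we have $\|(D^2\phi)^{-1}\|\lesssim\tau^{-1}$. On a ball of radius $c\tau$ about such a point, both $\nabla\phi$ and $\nabla P$ are therefore injective. Their inverses have Lipschitz constant $O(\tau^{-1})$, and their images contain balls of radius $c'\tau^2$ about the images of the center.

Consequently the critical points within distance $c\tau$ of $\operatorname{supp}\beta$ are $\gtrsim\tau$ apart. By \eqref{taylor}, each is within $O(\tau^{A-1})$ of a nondegenerate solution of $\nabla P=-x/t$. By B\'ezout's theorem there are $O_\e(1)$ of them.

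The same inverse function estimate bounds $|\nabla\phi+x/t|$ from below by a power of $\tau$ at the points of $\operatorname{supp}\beta$ whose distance from these critical points is at least a power of $\tau$. We integrate by parts there. Near each critical point we use the Morse lemma and stationary phase \cite[Chapter VIII]{St}. All derivatives that occur are bounded by powers of $\tau^{-1}$ depending only on $n$. Thus
\[
\tau^{-\frac1{n+1}}|K(x,t)|\lesssim\tau^{-\frac12}|t|^{-d/2}+\tau^{-C}|t|^{-d/2-1}.
\]
For $A$ large this proves \eqref{decay}.

For each fixed $t$, convolution with $K_\infty(\cdot,t)$ has norm $O(\tau^{1/(n+1)})$ on $L^2(\R^d)$. Interpolating with \eqref{decay} and using \eqref{exps}, its norm from $L^p(\R^d)$ to $L^{p'}(\R^d)$ is at most a constant times
\[
\tau^{\frac1{n+1}}\big(\tau^{-\frac12}|t|^{-d/2}\big)^{\frac2{n+1}}=|t|^{-\frac{n-1}{n+1}}.
\]
The Hardy--Littlewood--Sobolev inequality in $t$ gives $\|K_\infty*f\|_{p'}\lesssim\|f\|_p$. Together with Step 1, this proves \eqref{dyadic} and Theorem \ref{main}. \qed

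\section{Proof of Corollaries \ref{strich} and \ref{green}}\label{sec5}

Corollary \ref{strich} is the dual of \eqref{main1} with $n=d+1$.

For Corollary \ref{green}, note that $\kappa_k(\xi)\lesssim\sup_V|\det(D^2\phi(\xi)|_V)|$, where $V$ runs over the $k$-dimensional subspaces of $\R^{n-1}$. As $M$ varies over symmetric matrices, the functions $V\mapsto\det(M|_V)$ lie in a finite dimensional space. So the supremum is comparable to the maximum over a fixed finite set of subspaces, and it suffices to treat one of them.

After a rotation, write $\xi=(v,\zeta)$ with $v\in V=\R^k$. Let $f_\zeta$ be the partial Fourier transform of $f$ in the variables dual to $\zeta$. It is a function on $\R^{k+1}$. Apply \eqref{main1} to $\phi(\cdot,\zeta)$, on finitely many unit cubes, with a constant uniform over bounded $\zeta$. With $r=p_{k+1}$, the integral in question is at most a constant times
\[
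\int_{|\zeta|\lesssim1}\|f_\zeta\|_r^2\,d\zeta\lesssim\Big(\int\|f_\zeta\|_r^{r'}d\zeta\Big)^{2/r'}\lesssim\|f\|_r^2.
\]
The last step uses the inequalities of Minkowski and Hausdorff--Young. \qed

\appendix

\section{Higher dimensions}\label{high}

Apart from the induction on $n$, the hypothesis $n\le9$ was used only in Case 2 of the proof of Theorem \ref{local}, to deduce $m\le4$ from $2m\le n$. For $n\ge10$, fivefolds occur in that case, and the proof of Lemma \ref{lines} breaks down.

For instance, the adjoint variety of the group $G_2$ is a fivefold in $\PP^{13}$. The directions of its lines through a point form a twisted cubic, which spans a contact hyperplane (see \cite{Hw}). So the distribution $R$ is not integrable. We have no argument that handles functions concentrated near such a variety.

\section{Sharpness of Theorem \ref{main}}\label{sharp}

If $\int|\hat f|^2d\mu\lesssim\|f\|_p^2$, then testing with a bump function adapted to a box $B$ gives
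\begin{equation}\label{knapp}
\mu(B)\lesssim|B|^{2/p'}.
\end{equation}
Boxes of dimensions $r\times\dots\times r\times r^2$ at a point of nonzero curvature show that $p\le p_n$ is necessary, unless $H_\phi$ vanishes identically on the cube.

To see that $\e>0$ is needed in \eqref{main1}, we adapt Sj\"olin's oscillating curve \cite{Sj}. Let $g(t)=e^{-1/t}\sin(t^{-3})$ for $t>0$ and $g(t)=0$ otherwise, and take
\[
\phi(\xi)=g(\xi_1)+\xi_2^2+\dots+\xi_d^2.
\]
For small $r$ put $h=e^{-1/r}$. On $[r,r+r^2]$ we have $|g|\lesssim h$, while $|g''|\gtrsim hr^{-8}$ on a fixed proportion of this interval. The box
\[
B=[r,r+r^2]\times[0,h^{1/2}]^{d-1}\times[-Ch,Ch]
\]
therefore satisfies
\[
\mu_{\mathcal M_\phi}(B)\gtrsim r^2h^{\frac{d-1}2}(hr^{-8})^{\frac1{n+1}}\gtrsim r^{-\frac4{n+1}}|B|^{\frac{n-1}{n+1}}.
\]
As $r\to0$, this contradicts \eqref{knapp} with $p=p_n$.

\begin{thebibliography}{CDMM90}

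\bibitem[BCR98]{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[CKZ13]{CKZ} A. Carbery, C. Kenig and S. Ziesler, Restriction for homogeneous polynomial surfaces in $\R^3$, \emph{Trans. Amer. Math. Soc.} 365 (2013).

\bibitem[CDMM90]{CDMM} M. Cowling, S. Disney, G. Mauceri and D. M\"uller, Damping oscillatory integrals, \emph{Invent. Math.} 101 (1990).

\bibitem[Gre81]{Gl} A. Greenleaf, Principal curvature and harmonic analysis, \emph{Indiana Univ. Math. J.} 30 (1981).

\bibitem[Gre19]{Gr} P. Gressman, On the Oberlin affine curvature condition, \emph{Duke Math. J.} 168 (2019).

\bibitem[GH79]{GH} P. Griffiths and J. Harris, Algebraic geometry and local differential geometry, \emph{Ann. Sci. \'Ecole Norm. Sup.} 12 (1979).

\bibitem[Gut16]{Gu} L. Guth, A restriction estimate using polynomial partitioning, \emph{J. Amer. Math. Soc.} 29 (2016).

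\bibitem[GK15]{GK} L. Guth and N. H. Katz, On the Erd\H{o}s distinct distances problem in the plane, \emph{Ann. of Math.} 181 (2015).

\bibitem[GMO24]{GMO} L. Guth, D. Maldague and C. Oh, $\ell^2$ decoupling theorem for surfaces in $\R^3$, arXiv preprint, 2024.

\bibitem[Hwa01]{Hw} J.-M. Hwang, Geometry of minimal rational curves on Fano manifolds, ICTP Lecture Notes 6, 2001.

\bibitem[Kol96]{Ko} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Li22]{Li} J. Li, $L^2$ affine Fourier restriction theorems for smooth surfaces in $\R^3$, arXiv:2210.15015.

\bibitem[LY21]{LY} J. Li and T. Yang, Decoupling for smooth surfaces in $\R^3$, arXiv:2110.08441.

\bibitem[Obe10]{Ob} D. Oberlin, A uniform Fourier restriction theorem for surfaces in $\R^d$, arXiv:1010.0531.

\bibitem[Rog94]{Ro} E. Rogora, Varieties with many lines, \emph{Manuscripta Math.} 82 (1994).

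\bibitem[Sj\"o74]{Sj} P. Sj\"olin, Fourier multipliers and estimates of the Fourier transform of measures carried by smooth curves in $\R^2$, \emph{Studia Math.} 51 (1974).

\bibitem[Ste93]{St} E. M. Stein, \emph{Harmonic analysis}, Princeton University Press, 1993.

\bibitem[Tom75]{To} P. Tomas, A restriction theorem for the Fourier transform, \emph{Bull. Amer. Math. Soc.} 81 (1975).

\bibitem[YC04]{YC} Y. Yomdin and G. Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\end{thebibliography}

\end{document}
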